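# The full Mordell–Lang conjecture in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mordell–Lang conjecture of Abramovich and Voloch for all finite rank subgroups of all semiabelian varieties in characteristic $p$, with no restriction on $p$-power division points. More generally, we prove "Mordell–Lang plus Bogomolov" over function fields of characteristic $p$. We also describe the intersection of a subvariety with a division group exactly, in terms of Frobenius orbits.

## 1. Introduction

Let $L$ be an algebraically closed field of characteristic $p>0$, let $\mathbb F=\overline{\mathbb F}_p$, and let $G$ be a semiabelian variety over $L$. Subvarieties are closed and irreducible, algebraic subgroups are reduced, and "dense" means Zariski dense.

A *division group* is a group
$$\Gamma=\Lambda^{\rm div}=\{x\in G(L): nx\in\Lambda\text{ for some }n\ge1\},$$
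where $\Lambda\subset G(L)$ is finitely generated. Every subgroup of finite rank lies in one. Division groups are preserved by images under surjective homomorphisms and by preimages under homomorphisms with finite kernel.

**Definition.** Let $k\subset L$ be algebraically closed. A subvariety of $G$ is *$k$-constant* if it equals $\tau+f(W_0)$, where $\tau$ is torsion, $W_0$ is a subvariety of a semiabelian variety $G_0$, both defined over $k$, and $f:G_{0,L}\to G$ is a homomorphism with finite kernel. A subvariety $X$ is *$(k,\Gamma)$-special* if, for some $\gamma\in\Gamma$, the image of $X-\gamma$ in $G/\operatorname{Stab}^0(X)$ is $k$-constant.

### Results

**Theorem A (full Mordell–Lang).** *Let $\Gamma\subset G(L)$ be a division group and $X\subset G$ a subvariety. Then $X\cap\Gamma$ is dense in $X$ if and only if $X$ is $(\mathbb F,\Gamma)$-special.*

For example, if $A$ is an abelian variety over a finitely generated field $K$, then $A(K^{\rm perf})\subset A(K)^{\rm div}$. So for every $X\subset A$, the closure of $X(K^{\rm perf})$ is a finite union of special subvarieties.

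**Theorem B (Mordell–Lang plus Bogomolov).** *Let $k$ be algebraically closed of characteristic $p$, and let $K/k$ be finitely generated of positive transcendence degree. Let $G$ be a semiabelian variety over $\overline K$, with canonical height $\hat h$ relative to a polarization of $K/k$. For a division group $\Gamma\subset G(\overline K)$ and a subvariety $X\subset G$, the following are equivalent.*

1. *For every $\varepsilon>0$, the set $X\cap(\Gamma+\{z:\hat h(z)<\varepsilon\})$ is dense in $X$.*
2. *$X$ is $(k,\Gamma)$-special.*

**Theorem C (structure of the intersection).** *Let $\Gamma\subset G(L)$ be a division group and $X\subset G$ a closed subset. Then $X\cap\Gamma$ is a finite union of sets*
$$\{x\in\Gamma:\pi(x-\gamma)\in f(O)\},\qquad O=\Big\{\sum_{j=1}^rF^{n_j}\alpha_j:n\in M\Big\}+Y(\mathbb F),$$
*with $f(O)\subset\pi(\Gamma)$. Here:*

- *$\gamma\in\Gamma$, and $\pi:G\to G/H$ is the quotient by a connected algebraic subgroup;*
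- *$G_0$ is a semiabelian variety over a finite field, with Frobenius $F$, and $f:G_{0,L}\to G/H$ is a homomorphism with finite kernel;*
- *$\alpha_j\in G_0(L)$, $Y\subset G_0$ is a subvariety over $\mathbb F$, and $M$ is a subgroup of $\mathbb Z^r$.*

### Previous results

Abramovich and Voloch [AV] formulated the conjecture in 1992. The following cases were known.

- Hrushovski [Hr] proved it for subgroups of the *prime-to-$p$* division hull of a finitely generated group.
- Pink–Rössler [PR] and Scanlon [Sc] proved it for the torsion subgroup.
- Ghioca–Moosa [GM] proved it when $X$ is a curve (see also Kim [Ki]) and when $G$ is defined over a finite field. In the latter case they also determined the structure of the division points on $X$. They reduced the general case to points over $K^{\rm perf}$.
- Rössler [Rö] and Ambrosi [Am] obtained further cases by proving that $A(K^{\rm perf})$ is finitely generated under suitable hypotheses. Finite generation fails in general, even for ordinary $A$ without isotrivial factors, by an example of Helm (see [Am]).

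Mordell–Lang plus Bogomolov is due to Poonen [Po], Zhang [Z2] and Rémond [Ré] over number fields. Liu [Li] recently proved it over function fields of characteristic zero, and notes that his method, based on a Vojta inequality, does not work in characteristic $p$. Theorem B is his statement in characteristic $p$.

For finitely generated groups, the intersection was described by Moosa–Scanlon [MS], Ghioca [Gh] and Ghioca–Yang [GY]. The last paper corrects a step in [Gh] and shows that preimages under $\pi$ must appear in such descriptions.

Theorems A, B and C need no hypothesis on $\dim X$, the $p$-rank, the endomorphisms or the isotriviality of $G$.

### Method

We start from the idea of Ghioca [Gh]. He enlarges a group to a Frobenius-stable one and removes the stabilizer, so that points become sums $c+\sum F^{n_j}\alpha_j$. Membership in the original group is then a system of linear recurrence equations, which Laurent's theorem solves. In §3 we apply this to division groups, with exponents of both signs. It locates the translating point in Hrushovski's theorem, and it produces the groups $M$ in Theorem C.

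In such a sum, the terms with $n_j\ge0$ lie in a finitely generated group, while those with $n_j<0$ have bounded height. Our main observation (§4) is that this splitting survives when $G$ has no Frobenius endomorphism. Every point of $\Gamma$ is $a+b$ with $a\in\Lambda$ and $b$ of bounded height, and in the limit $a$ and $b$ are *algebraically independent*, however inseparable $b$ is. We then treat $a$ by §3 and $b$ by the geometric Bogomolov theorem.

That theorem is due to Xie–Yuan [XY] for abelian varieties and to the preprint of Luo–Yu [LY] for semiabelian varieties. Our results for abelian varieties do not depend on [LY].

## 2. Preliminaries

### 2.1. Constant subvarieties

Torsion points are dense in every algebraic subgroup of a semiabelian variety. So if $G_0$ is defined over an algebraically closed field $k$, then so are its algebraic subgroups over any larger field. Taking graphs, so are homomorphisms between such groups. We call this *rigidity*. In particular, the $k$-constant subvarieties of $G_0$ are those defined over $k$.

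Dividing $G_0$ by the reduced kernel, we may always take $f$ in the definition to be injective on points. A power of the relative Frobenius of $G_0$ then factors through $f(G_0)$. Hence a special subvariety has the form usually stated in the conjecture, namely the one in (Hr) below.

Call a semiabelian variety *isotrivial* if it is isogenous to one defined over $k$. By rigidity, a semiabelian variety that maps with finite kernel to an isotrivial one is isotrivial.

**Lemma 1.** *(a) Products of $k$-constant subvarieties, and closures of their images under homomorphisms, are $k$-constant.*

*(b) Let $\varphi:G\to G'$ be a homomorphism and let $W\subset G'$ be $k$-constant. If $G$ is isotrivial or $\ker\varphi$ is finite, then every component of $\varphi^{-1}(W)$ is $k$-constant.*

*Proof.* (a) Products are clear. For an image under $\varphi$, divide $G_0$ by the reduced kernel of $\varphi f$, which is defined over $k$.

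(b) Write $W=\tau+f(W_0)$ with $n\tau=0$. Suppose first that $G$ is defined over $k$. The set $T=\{(g,z):\varphi(g)-f(z)=\tau\}$ is a union of components of the subgroup $\{n\varphi(g)=nf(z)\}$ of $G\times G_0$. So $T$ is defined over $k$, and hence so is $\varphi^{-1}(W)=\mathrm{pr}_1(T\cap(G\times W_0))$. The isotrivial case follows by (a).

If $\ker\varphi$ is finite, then $P=\varphi^{-1}(f(G_0))^0$ is isotrivial, and each component of $\varphi^{-1}(W)$ lies in a torsion translate of $P$. Apply the isotrivial case to $P$. ∎

### 2.2. Heights

Let $K/k$ be as in Theorem B. Noether normalization of the polarized model gives a transcendence basis $t=(t_1,\dots,t_e)$ for which the Weil height is, up to a constant factor, the usual height $h$ on $\mathbb P^n(\overline{k(t)})$. If a point has coprime coordinates in $k[t]$, its height is their maximal degree.

Write $G$ as an extension of an abelian variety $A$ by $\mathbb G_m^s$, and compactify the fibres to $(\mathbb P^1)^s$. Let $\mathcal M$ be the boundary divisor and $\mathcal N$ the pullback of a symmetric ample class on $A$. The canonical height is $\hat h=\hat h_{\mathcal M}+\hat h_{\mathcal N}$, with summands homogeneous of degrees one and two. As in [Li], we use
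$$\rho=\hat h_{\mathcal M}+\hat h_{\mathcal N}^{1/2},$$
which is bounded, or tends to zero, exactly when $\hat h$ does. The following facts are standard; see [LY, §§2–3] and [Li, §2.1].

**(H1)** The function $\rho$ is a seminorm on $G(\overline K)\otimes\mathbb Q$. For a homomorphism $\varphi$ we have $\rho\circ\varphi\le C\rho$. If $\ker\varphi$ is finite, then also $\rho\le C\rho\circ\varphi$.

**(H2)** The height $\hat h$ differs by a bounded function from a positive multiple of $h$ in a projective embedding of $G$. If $G$ and all choices are defined over $k$, the difference is zero, since heights attached to constant models are exactly functorial. In that case $\rho$ vanishes on $G(k)$.

The next lemma is the analogue of a lemma in [Li, §2].

**Lemma 2.** *Let $\Gamma=\Lambda^{\rm div}$ and $c\in G(\overline K)$. If $\inf_{\gamma\in\Gamma}\rho(c-\gamma)=0$, then the infimum is attained.*

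*Proof.* Enlarge $K$ so that $G$ and $\Lambda_1=\Lambda+\mathbb Zc$ are defined over it. By Lang–Néron, the positive values of $\hat h_{\mathcal N}$ on $\Lambda_1$ are bounded away from zero [Co, Theorems 7.1 and 9.15].

The height $\hat h_{\mathcal M}$ is a positively weighted sum of terms $|\ell_{j,v}|$, where $v$ runs over the places of $K$ and $\ell_{j,v}$ is the logarithm of the canonical metric on the $j$-th line bundle defining the extension. Each $\ell_{j,v}$ is a homomorphism, and it takes rational values on $G(K)$ by Néron's theory [La, Ch. 11]. Only finitely many are nonzero on $\Lambda_1$. So the positive values of $\hat h_{\mathcal M}$, and hence of $\rho$, on $\Lambda_1$ are also bounded away from zero.

It follows that $\rho$ extends to a norm on $(\Lambda_1/\{\rho=0\})\otimes\mathbb R$. Indeed, large multiples of a nonzero null vector would come arbitrarily close to nonzero lattice points. The image of $c$ therefore lies in the real span of the image of $\Lambda$, and hence in its rational span. ∎

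### 2.3. Quoted theorems

**(Hr)** Hrushovski [Hr]. *If $X\subset G$ is a subvariety having dense intersection with a finitely generated subgroup, then $X=c+g^{-1}(X_0)$. Here $c\in G(L)$, $g$ is a homomorphism from a semiabelian subvariety of $G$ onto a semiabelian variety defined over $\mathbb F$, and $X_0$ is defined over $\mathbb F$.*

**(MS)** Moosa–Scanlon [MS]. *Let $G$ be defined over $\mathbb F_q$, with Frobenius $F$. Let $\Lambda\subset G(L)$ be a finitely generated $F$-stable subgroup and $X\subset G_L$ a subvariety. Then $X\cap\Lambda$ is a finite union of sets*
$$c+\Big\{\sum_{j=1}^rF^{\delta n_j}\alpha_j:n_j\ge0\Big\}+\Lambda',$$
*where $c,\alpha_j\in G(L)$, $\delta\ge1$, and $\Lambda'\subset\Lambda$ is a subgroup.*

**(Lau)** Laurent [Lau]. *A closed subset of $\mathbb G_m^n$ over $\overline{\mathbb Q}$ meets a finitely generated subgroup in a finite union of cosets of subgroups.*

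**(Bog)** Xie–Yuan [XY, Theorem 1.1]; Luo–Yu [LY, Theorem 1.1]. *In the setting of Theorem B, the set $\{x\in X:\hat h(x)<\varepsilon\}$ is dense in $X$ for every $\varepsilon>0$ if and only if the image of $X$ in $G/\operatorname{Stab}^0(X)$ is $k$-constant.*

### 2.4. Ultrapowers

We use an ultrafilter on an index set, chosen as needed in each proof, and write $S^*$ for the ultrapower of a set $S$. Statements about $x=(x_i)\in S^*$ refer to almost all $i$, and limits are taken along the ultrafilter. The field $L^*$ is algebraically closed, and $G(L)^*=G(L^*)$.

For an algebraically closed field $E$ with $L\subset E\subset L^*$, let $\operatorname{loc}(x/E)$ be the smallest subvariety over $E$ containing $x$. If $x\in S^*$ with $S\subset G(L)$, then $S$ meets $\operatorname{loc}(x/L)$ in a dense set.

Conversely, if $S$ is dense in a subvariety $X$, we can arrange that some $x\in S^*$ has $\operatorname{loc}(x/L)=X$. To do so, index by the proper closed subsets $Y\subset X$, choose $x_Y\in S\setminus Y$, and take an ultrafilter containing all tails of this directed set. For a family of dense sets $S_\varepsilon$, index by pairs $(Y,\varepsilon)$ with $\varepsilon\to0$.

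We shall use the following remark.

**(S)** *If $X=\operatorname{loc}(x/L)$ and $H$ is an algebraic subgroup of $G_{L^*}$ with $x+H\subset X$, then $H$ stabilizes $X$.*

Indeed, by rigidity the closed set $\{y\in X:y+H\subset X\}$ is defined over $L$, and it contains $x$.

## 3. Frobenius exponents

The following lemma adapts the central argument of [Gh]. Note that $F$ is bijective on $G(L)$.

**Lemma 3.** *Let $G$ be defined over $\mathbb F_q$, with Frobenius $F$. Let $\Gamma$ be a division group and let $c,\alpha_1,\dots,\alpha_r\in G(L)$. Then*
$$\mathcal E=\Big\{n\in\mathbb Z^r:c+\sum_jF^{n_j}\alpha_j\in\Gamma\Big\}$$
*is a finite union of cosets of subgroups of $\mathbb Z^r$. If $\min_j|n_j|$ is unbounded on $\mathcal E$, then $c\in\Gamma$.*

*Proof.* Frobenius is semisimple on the toric part and on the abelian quotient, with eigenvalues of absolute value $q$ and $q^{1/2}$ respectively. So $F$ satisfies a monic integer polynomial with distinct roots $\theta_1,\dots,\theta_u$, all of absolute value greater than one. In $G(L)\otimes\overline{\mathbb Q}$ we can therefore write $F^n\alpha_j=\sum_l\theta_l^n\alpha_{jl}$ for all $n\in\mathbb Z$.

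The group $G(L)/\Gamma$ is a $\mathbb Q$-vector space. With bars denoting images in $(G(L)/\Gamma)\otimes\overline{\mathbb Q}$, the set $\mathcal E$ is defined by
$$\bar c+\sum_{j,l}\theta_l^{n_j}\bar\alpha_{jl}=0.\tag{1}$$
This is a finite system of linear equations in the coordinates of the homomorphism $n\mapsto(\theta_l^{n_j})\in\mathbb G_m^{ru}(\overline{\mathbb Q})$. The first assertion follows from (Lau).

If $\min_j|n_j|$ is unbounded, then on one of the cosets $n^0+M$ no coordinate is constant. All the characters $m\mapsto\theta_l^{m_j}$ of $M$ are then nontrivial. By (1) and the linear independence of characters, $\bar c=0$. ∎

**Proposition 4.** *Let $\Lambda\subset G(L)$ be finitely generated, let $a\in\Lambda^*$, and put $Z=\operatorname{loc}(a/L)$.*

*(a) $Z$ is $(\mathbb F,\Lambda^{\rm div})$-special.*

*(b) If $G$ is defined over $\mathbb F_q$ and $Z$ has finite stabilizer, then $a\in O^*$ for some set $O=c+\{\sum_jF^{\delta n_j}\alpha_j:n\in\mathbb Z^r\}$ contained in $Z$.*

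*Proof.* Assume first the hypotheses of (b). Apply (MS) to the finitely generated group $\mathbb Z[F]\Lambda$. One of the resulting sets contains almost all $a_i$, so it is dense in $Z$. Its subgroup $\Lambda'$ stabilizes $Z$ and is therefore finite.

Absorb into $c$ the contribution of $\Lambda'$ and the terms whose exponents are bounded along the ultrafilter. We obtain
$$a_i=c+\sum_{j=1}^rF^{\delta n_{ij}}\alpha_j,\qquad n_{ij}\to\infty\ \text{ for each }j,$$
where $O_+=\{\sum_jF^{\delta n_j}\alpha_j:n_j\ge0\}$ is a dense subset of $Z-c$. By Lemma 3, $c\in\Lambda^{\rm div}$; this is trivial if $r=0$.

Since $F^\delta O_+\subset O_+$, we have $F^\delta(Z-c)=Z-c$. So $Z-c$ is defined over a finite field, and it contains $F^{-\delta n}O_+$ for all $n$. This proves (b), and (a) in this case.

For (a) in general, pass to the quotient by $\operatorname{Stab}^0(Z)$, and translate by a point of $Z\cap\Lambda$ so that $0\in Z$. By (Hr) and Lemma 1(b), $Z$ is a translate of an $\mathbb F$-constant subvariety. Hence $Z\subset f(G_0)$, with $G_0$ defined over a finite field and $f$ injective on points. Apply the first case to $f^{-1}(a)$ and $f^{-1}(\Lambda)$. ∎

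## 4. Splitting a point

In §§4–6 we work in the setting of Theorem B. Put $k_1=\mathbb F_p$ if $k=\mathbb F$, and $k_1=k$ otherwise. Let $R=k_1(t)$, so that $\overline R=\overline K$. Let $E$ be the algebraic closure of $k_1^*(t)$ in $\overline K{}^*$. Then $E\supset\overline K$. Since a finite field equals its ultrapower,
$$E=\overline K\quad\text{when }k=\mathbb F.\tag{2}$$

**Lemma 5.** *Let $u_1,\dots,u_n\in R$ satisfy $\sum c_lu_l=0$ with $c\in\mathbb P^{n-1}(\overline K)$. Then they satisfy a nontrivial linear relation whose coefficients are polynomials in $k_1[t]$ of degree at most $n\,h(c)$.*

*Proof.* All conjugates of a vector representing $c$ under $\operatorname{Aut}(\overline K/R)$ are relations of the same height. Their span has a basis of at most $n$ conjugates, so its Plücker point has height at most $n\,h(c)$.

Let $c'$ be a row of the reduced echelon basis of this span. Up to signs and a common factor, its nonzero entries are Plücker coordinates, so $h(c')\le n\,h(c)$. It is fixed by $\operatorname{Aut}(\overline K/R)$. Its entries therefore lie in $k_1(s)$, where $s_j=t_j^{1/Q}$ for some power $Q$ of $p$.

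Scale $c'$ so that its entries are coprime polynomials in $s$. Raising them to the $Q$-th power shows that $\deg_sc'=Q\,h(c')$. Write
$$c'=\sum_{\mu\in\{0,\dots,Q-1\}^e}s^\mu c_\mu(t),\qquad c_\mu\in k_1[t]^n.$$
Then $\deg_tc_\mu\le(\deg_sc')/Q=h(c')$. The monomials $s^\mu$ are linearly independent over $R$, so each $c_\mu$ is a relation. At least one is nonzero. ∎

The bound does not depend on $Q$. This is why $p$-power division points cause no difficulty below.

**Proposition 6.** *Let $\Gamma=\Lambda^{\rm div}$. Let $x\in G(\overline K)^*$ satisfy $\rho(x-\gamma)\to0$ for some $\gamma\in\Gamma^*$, and put $X=\operatorname{loc}(x/\overline K)$. Then $x=a+b$ with $a\in\Lambda^*$, in such a way that the following hold.*

*(a) For every $\varepsilon>0$ there is $\gamma_\varepsilon\in\Gamma$ with $\rho(b-\gamma_\varepsilon)<\varepsilon$.*

*(b) The varieties $V=\operatorname{loc}(a/E)$ and $U=\operatorname{loc}(b/E)$ satisfy $V+U\subset X$.*

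*(c) If $X$ has finite stabilizer, so do $V$ and $U$.*

*Proof.* Choose $\lambda_1,\dots,\lambda_r\in\Lambda$ forming a basis of $\Gamma\otimes\mathbb Q$, and write $\gamma_i=\sum_jr_{ij}\lambda_j$ in that space. Put $a_i=\sum_j\lfloor r_{ij}\rfloor\lambda_j$ and $b=x-a$. The vectors of fractional parts converge in $[0,1]^r$ along the ultrafilter. Approximating their limit by a rational vector gives (a).

Let $\mathcal B\subset\overline K{}^*$ be the subfield of elements of bounded height. By (a) and (H2), $b\in G(\mathcal B)$.

The fields $R^*$ and $\mathcal B$ both contain $k_1^*(t)$, and they are linearly disjoint over it. Indeed, suppose that finitely many elements of $R^*$ are linearly dependent over $\mathcal B$. Lemma 5, applied at each index, gives a nontrivial relation with polynomial coefficients of bounded degree. That is a relation over $k_1^*[t]$.

Now $G$ and $\Lambda$ are defined over a fixed finite extension of $R$, so the coordinates of $a$ are algebraic over $R^*$. Hence $a$ and $b$ are algebraically independent over $E$; that is,
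$$\operatorname{loc}((a,b)/E)=V\times U.$$
Since $a+b\in X$, this gives (b).

If $H$ stabilizes $V$ or $U$, then $x+H\subset V+U\subset X$. So (c) follows from (S). ∎

## 5. Points that cluster

This section uses the difference map of Faltings and Zhang [Z1]. It follows the treatment of bounded height in [Li, §3], with proofs valid in characteristic $p$.

Define $\partial_m(x_1,\dots,x_m)=(x_2-x_1,\dots,x_m-x_1)$, and let $D_m\subset G^{m-1}$ be the closure of $\partial_m(X^m)$.

**Lemma 7.** *If $X$ has finite stabilizer $S$ and $m>\max(1,\dim G)$, then $\partial_m$ is generically finite on $X^m$ and $D_m$ has finite stabilizer.*

*Proof.* We may assume $d=\dim X>0$. Fix $v\in G^m$ with $v_1=0$. Consider the pairs $(x,u)\in X^m\times G$ with $x_j+u+v_j\in X$ for all $j$.

The pairs with $u\notin\bigcup_j(S-v_j)$ form a set of dimension at most $\dim G+m(d-1)<md$. For each of the finitely many other $u$, the corresponding $x$ form a proper closed subset of $X^m$, unless $u+v_j\in S$ for all $j$. So for general $x$, any such $u$ satisfies $u+v_j\in S$ for all $j$.

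Taking $v=0$ gives generic finiteness. If $(v_2,\dots,v_m)$ stabilizes $D_m$, then some $u$ exists for general $x$, so every $v_j$ lies in $S$. ∎

**Proposition 8.** *Let $X$ have finite stabilizer. Suppose that for each $\varepsilon>0$ there is $\gamma_\varepsilon\in\Gamma$ such that $\{x\in X:\rho(x-\gamma_\varepsilon)<\varepsilon\}$ is dense in $X$. Then $X-\gamma$ is $k$-constant for some $\gamma\in\Gamma$.*

*Proof.* Fix $m$ as in Lemma 7 and put $d=\dim X$. Taking differences cancels $\gamma_\varepsilon$, so $D_m$ and $D_{m+1}$ have dense sets of arbitrarily small points. By Lemma 7 and (Bog), both are $k$-constant.

The projection $\mathrm{pr}:D_{m+1}\to D_m$ has general fibre of dimension $d$, and $k$-constant points are dense in $D_m$. Choose a $k$-constant point $w=\partial_m(x_1,\dots,x_m)$, with $x_j\in X$, whose fibre has dimension $d$. Then $\{w\}\times(X-x_1)$ is a component of that fibre. Writing $D_{m+1}=\tau+g(W_1)$ as in the definition, the fibre is
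$$\tau+g\big(W_1\cap(\mathrm{pr}\circ g)^{-1}(w-\mathrm{pr}\,\tau)\big).$$
Its components are $k$-constant by Lemma 1. Hence $X=c+f(W)$, where $c\in G(\overline K)$, $W\subset G_0$ is defined over $k$, and $f$ has finite kernel. The stabilizer of $W$ is finite.

It remains to locate $c$. By §2.4, choose $z=(z_1,\dots,z_m)$ with $\operatorname{loc}(z/\overline K)=W^m$, and $\gamma'\in\Gamma^*$, such that $\rho(c+f(z_j)-\gamma')\to0$ for all $j$. By (H1), $\rho(z_j-z_1)\to0$.

Let $\mathcal I=\{\xi\in\overline K{}^*:h(\xi)\to0\}$. All places are nonarchimedean, so the height of a sum or product is at most the sum of the heights. Likewise, the height of a root of a monic polynomial is at most the sum of the heights of its coefficients. Thus $\mathcal I$ is an algebraically closed field containing $k$. By (H2), $G_0(\mathcal I)$ consists exactly of the points with $\rho\to0$.

So $\partial_m(z)$ has coordinates in $\mathcal I$. Since $\partial_m$ is generically finite on $W^m$ and defined over $k$, so does $z$. Therefore $\rho(z_1)\to0$, and $\rho(c-\gamma')\to0$.

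By Lemma 2, $\rho(c-\gamma)=0$ for some $\gamma\in\Gamma$. The point $c-\gamma$ is $k$-constant by (Bog). Hence $X-\gamma=(c-\gamma)+f(W)$ is $k$-constant by Lemma 1(a). ∎

## 6. Proofs of Theorems A and B

The next proposition lets us replace $a$ by points of bounded height. Theorem A needs only its first case.

**Proposition 9.** *Assume that $k=\mathbb F$, or that $k$ has infinite transcendence degree over $\mathbb F$. Let $\Lambda\subset G(\overline K)$ be finitely generated, let $a\in\Lambda^*$, and suppose that $V=\operatorname{loc}(a/E)$ has finite stabilizer. Then there is $c\in\Lambda^{\rm div}$ such that the points $v\in V(\overline K{}^*)$ with $\rho(v-c)=0$ are dense in $V$.*

*Proof.* If $k=\mathbb F$, then $E=\overline K$ by (2). By Proposition 4, $V-c$ is $\mathbb F$-constant for some $c\in\Lambda^{\rm div}$, so its torsion points are dense.

In the second case, $V$ may depend on parameters in $k^*$. We record these parameters in a finitely generated subgroup of a larger semiabelian variety.

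*Step 1: specializations detect linear relations.* Choose an algebraically closed $k_0\subset k$ of finite transcendence degree such that $G$ and $\Lambda$ are defined over $\Omega=\overline{k_0(t)}$. Choose $k_0$-embeddings $\sigma_1,\sigma_2,\ldots:\Omega\to k$ such that the entries of all the tuples $\sigma_j(t)$ are algebraically independent over $k_0$. For $u_1,\dots,u_m\in\Omega$ and $\beta\in k^m$, we claim that
$$\sum_l\beta_lu_l=0\iff\sum_l\beta_l\sigma_j(u_l)=0\ \text{ for }1\le j\le m.\tag{3}$$

Expanding in a basis, we may assume that the $u_l$ are linearly independent over $k_0$. The left side then forces $\beta=0$, because $\Omega$ and $k$ are linearly disjoint over $k_0$. So does the right side, because $\det(\sigma_ju_l)\ne0$. The latter follows by induction, expanding along the last row, since $\sigma_m(\Omega)$ is linearly disjoint over $k_0$ from the compositum of the earlier $\sigma_j(\Omega)$.

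*Step 2: $V$ is a component of a fibre.* Let $\xi$ be the tuple of coordinates of $a$ in an affine chart over $\Omega$. The ideal of $(t,\xi)$ over $k^*$ is generated in degrees at most $D$, for some $D$. Let $m$ be the number of monomials of degree at most $D$, and put
$$C=\sigma_1G\times\dots\times\sigma_mG,\qquad\kappa=(\sigma_1a,\dots,\sigma_ma)\in C(k^*).$$
The semiabelian variety $C$ is defined over $k$.

Apply (3), at each index, to the monomials in $(t,\xi)$. It shows that the part of the ideal of degree at most $D$ is the kernel of a matrix with entries in $k(\kappa)$. So the ideal is generated by polynomials over $k(\kappa)$, and $(t,\xi)$ has the same transcendence degree over $k(\kappa)$ as over $k^*$. As $t$ is algebraically independent over $k^*$,
$$\operatorname{trdeg}\big(a/\overline K(\kappa)\big)=\operatorname{trdeg}(a/E)=\dim V.$$

Let $Z=\operatorname{loc}((a,\kappa)/\overline K)\subset G\times C$. Its fibre $Z_\kappa\subset G$ contains $V$ and has the same dimension. So $V$ is a component of $Z_\kappa$.

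*Step 3: $Z$ is a translate of a constant subvariety.* Put $H=\operatorname{Stab}^0(Z)$. The identity component of $H\cap(G\times0)$ stabilizes each component of $Z_\kappa$, in particular $V$. Hence $H\cap(G\times0)$ is finite.

Apply Proposition 4 to $(a,\kappa)$ and the finitely generated group
$$\Lambda_1=\{(\lambda,\sigma_1\lambda,\dots,\sigma_m\lambda):\lambda\in\Lambda\}.$$
Absorbing the torsion translation, we obtain $(c,c')\in\Lambda_1^{\rm div}$ such that the image of $Z-(c,c')$ in $(G\times C)/H$ is $f(W_0)$. Here $W_0\subset G_0$ is defined over $\mathbb F$ and $f$ has finite kernel.

Let $P\subset G\times C$ be the preimage of $f(G_0)$. The natural map $P\to f(G_0)\times C$ has finite kernel $H\cap(G\times0)$, so $P$ is isotrivial. By Lemma 1(b), $Z-(c,c')$ is $k$-constant. Changing $(c,c')$ by torsion, we may write
$$Z=(c,c')+(g,g')(Z_0),$$
where $Z_0\subset P_0$ is defined over $k$ and $(g,g'):P_0\to G\times C$ is a homomorphism over $\overline K$.

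*Step 4: conclusion.* We have $c\in\Lambda^{\rm div}$. Also $c'\in C(k)$, because a positive multiple of $c'$ lies in $C(k)$. By rigidity, $g'$ is defined over $k$. Therefore
$$Z_\kappa=c+g(T),\qquad T=Z_0\cap g'^{-1}(\kappa-c'),$$
where $T$ is defined over the algebraically closed field $k^*$. The points $c+g(w)$ with $w\in T(k^*)$ are dense in $Z_\kappa$, so those lying on the component $V$ are dense in $V$. They satisfy $\rho(g(w))=0$ by (H1) and (H2). ∎

**Proof of Theorem B.** Condition 2 implies condition 1 by (Bog), applied to $X-\gamma$.

Assume condition 1. By (H1) we may pass to $G/\operatorname{Stab}^0(X)$, so that $X$ has finite stabilizer.

Suppose first that $k$ is as in Proposition 9. By §2.4, choose $x$ with $\operatorname{loc}(x/\overline K)=X$ and $\rho(x-\gamma)\to0$ for some $\gamma\in\Gamma^*$. Take $a,b,V,\gamma_\varepsilon$ from Proposition 6. Then $V$ has finite stabilizer; take $c\in\Gamma$ from Proposition 9.

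Let $\varepsilon>0$, and let $Y\subsetneq X$ be a closed subset defined over $\overline K$. The variety $V+b$ lies in $X$. It does not lie in $Y$, because it contains $x$. So there is $v\in V$ with $\rho(v-c)=0$ and $v+b\in X\setminus Y$. Moreover,
$$\rho\big(v+b-(c+\gamma_\varepsilon)\big)<\varepsilon.$$
At a suitable index, this gives a $\overline K$-point of $X\setminus Y$ within $\varepsilon$ of $c+\gamma_\varepsilon$. The point $c+\gamma_\varepsilon\in\Gamma$ does not depend on $Y$. So Proposition 8 applies, and $X$ is $(k,\Gamma)$-special.

For arbitrary $k$, choose an algebraically closed extension $k'$ of infinite transcendence degree, algebraically independent from $K$ over $k$. Extending constants preserves heights and condition 1. Thus $X-\gamma=f(W_0)$ for some $\gamma\in\Gamma$, with $W_0\subset G_0$ defined over $k'$ and $f$ a homomorphism over $\overline{Kk'}$ with finite kernel.

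Spread out $G_0$ and $W_0$ over a $k$-variety $T$, and spread out $f$ over a $\overline K$-variety $T'$ dominating $T_{\overline K}$. After shrinking $T'$, at each of its points the fibre of $G_0$ is semiabelian, that of $W_0$ is irreducible, $f$ has finite kernel, and $f(W_0)=X-\gamma$. Since $T(k)$ is dense in $T_{\overline K}$, some point of $T'(\overline K)$ lies above a point of $T(k)$. Specializing there shows that $X-\gamma$ is $k$-constant. ∎

**Proof of Theorem A.** If $X$ is $(\mathbb F,\Gamma)$-special, then torsion points are dense in $X-\gamma$, so $X\cap\Gamma$ is dense in $X$.

Conversely, suppose that $X\cap\Gamma$ is dense. The data $G$, $X$ and $\Gamma$ are defined over the algebraic closure of a finitely generated extension $K$ of $\mathbb F$. If $K=\mathbb F$, the conclusion is immediate. Otherwise apply Theorem B with $k=\mathbb F$. ∎

## 7. Proof of Theorem C

Let $G_0$ be a semiabelian variety over $\mathbb F_q$, with Frobenius $F$. An *orbit set* of period $\delta\ge1$ is a set
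$$c+\Big\{\sum_{j=1}^rF^{\delta n_j}\alpha_j:n\in\mathbb Z^r\Big\}+Y(\mathbb F),$$
where $c,\alpha_j\in G_0(L)$ and $Y$ is a subvariety over $\mathbb F$. For any multiple $\delta'$ of $\delta$, it is a finite union of orbit sets of period $\delta'$. Hence a sum of two orbit sets is a finite union of orbit sets.

The next lemma is a form of the isotrivial structure theorem of [GM]. We give a short proof from Proposition 6.

**Lemma 10.** *Let $\Lambda\subset G_0(L)$ be finitely generated and $F$-stable, and put $\Delta=\Lambda^{\rm div}$. Let $x\in\Delta^*$, and suppose that $W=\operatorname{loc}(x/L)$ has finite stabilizer. Then $x\in O^*$ for some orbit set $O\subset W$.*

*Proof.* The group $\Delta$ is stable under $F^{\pm1}$. If it is torsion, take $O=W(\mathbb F)$. Otherwise we may assume $L=\overline K$, with $K/\mathbb F$ as in Theorem B.

We use induction on $\dim W$. By Theorem A, after translating by a point of $\Delta$ we may assume that $W$ is defined over $\mathbb F$. Replacing $F$ by a power, we may assume $F(W)=W$. If $x\in G_0(\mathbb F)^*$, take $O=W(\mathbb F)$. This covers the case $\dim W=0$.

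Otherwise $h(x_i)>0$ for almost all $i$, in an embedding defined over $\mathbb F_q$. Since $x$ is generic on a variety of positive dimension, and $\Delta$ is countable, there is a family of positive integers tending to infinity along the ultrafilter. As $F$ multiplies heights by $q$, we can therefore choose $\nu\in\mathbb N^*$ such that the height of $x'=F^\nu x$ tends to infinity.

Put $W'=\operatorname{loc}(x'/\overline K)\subset W$ and $H=\operatorname{Stab}^0(W')$. The group $H$ is defined over a finite field, so $F^{-\nu_i}H$ equals one subgroup $H'$ for almost all $i$. Then $x+H'\subset W$, and (S) gives $H'=0$. Thus $W'$ has finite stabilizer.

Write $x'=a+b$ as in Proposition 6, so that $a\in\Lambda^*$ and $b\in\Delta^*$. By (2), their loci $V$ and $U$ are defined over $\overline K$. They have finite stabilizers, and $V+U\subset W$. Since $a$ has unbounded height, $\dim V>0$. It follows that $\dim U<\dim W$, for otherwise $v+U=W$ for all $v\in V$, and $V-V$ would stabilize $W$.

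Apply Proposition 4(b) to $a$ and the induction hypothesis to $b$. We find an orbit set $O'\subset W$ with $x'\in(O')^*$. Refining its period $\delta$, we may assume that $F^\delta$ preserves its variety $Y$. Choose $\nu_0\in\mathbb Z$ with $\nu\equiv\nu_0\pmod\delta$. Then
$$O=\bigcup_{n\in\mathbb Z}F^{\delta n-\nu_0}O'$$
is an orbit set, in which the base point of $O'$ contributes one more orbit. It lies in $W$, and $x\in O^*$. ∎

**Proof of Theorem C.** By Noetherian induction we may assume that $X$ is irreducible and $X\cap\Gamma$ is dense. Let $\pi$ be the quotient by $\operatorname{Stab}^0(X)$. By Theorem A,
$$\pi(X-\gamma)=f(W),$$
where $\gamma\in\Gamma$, $W\subset G_0$ is defined over a finite field and has finite stabilizer, and $f$ is injective on points. Put $\Gamma_0=f^{-1}(\pi(\Gamma))$, a division group. Then
$$X\cap\Gamma=\{x\in\Gamma:\pi(x-\gamma)\in f(W\cap\Gamma_0)\}.$$

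Following [Gh], enlarge $\Gamma_0$ to the division hull $\Delta$ of a finitely generated $F$-stable group. We claim that $W\cap\Delta$ is covered by a closed subset $W_1\subsetneq W$ and finitely many orbit sets contained in $W$. If not, some ultrafilter on $W\cap\Delta$ contains the complements of all proper closed subsets of $W$ and of all orbit sets contained in $W$. The identity family then contradicts Lemma 10.

The part of $X\cap\Gamma$ above $W_1$ is handled by induction. Let $O$ be one of the finitely many orbit sets. Its summand $Y(\mathbb F)$ consists of torsion points, so it lies in $\Gamma_0$. By Lemma 3, $O\cap\Gamma_0$ is therefore obtained by restricting the exponent vector to a finite union of cosets of subgroups of $\mathbb Z^r$.

For each coset, absorb a representative into the $\alpha_j$, and regard the base point $c$ as an additional $\alpha_j$ whose exponent is zero. The resulting sets lie in $\Gamma_0$ and have the form stated in the theorem. ∎
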